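\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[only,llbracket,rrbracket]{stmaryrd}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\Cb}{\overline{\mathbb{C}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ob}{\mathsf{b}}
\newcommand{\oc}{\mathsf{c}}
\newcommand{\ox}{\mathsf{x}}
\newcommand{\oy}{\mathsf{y}}
\newcommand{\erd}[1]{\llbracket #1\rrbracket}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
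\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global and local laws for real-root preservers]{Global and local laws for the roots of polynomials under arbitrary real-root preservers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Borcea and Br\"and\'en classified the linear operators that preserve real-rootedness. Campbell and Jalowy asked how these operators act on the distribution of the roots in the large degree limit, and gave the answer for the classical families of P\'olya, Schur and Benz. We give it for general real-root preservers. The limiting distribution is determined by the logarithmic limit of the symbol through a subordination equation, and convergence of the symbol is also necessary outside a degenerate case. Bounded operators that preserve monic polynomials act in the limit as free affine maps $\ox\mapsto\oc+\ob^{1/2}\ox\ob^{1/2}$.

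We also prove microscopic universality. At regular points of the bulk the polynomial converges to a cosine and the ratio of consecutive gaps is $1+O(1/n)$, although the input roots are only assumed to converge weakly. At soft edges the limit is the Airy function. This gives bulk and edge universality for the finite free convolution of two general polynomials. It also proves the cosine universality conjecture of Farmer and Rhoades for functions of exponential type, and for regularly varying zeros of non-integer order, with no evenness assumption. The main tool is an asymptotic form of Grace's apolarity theorem whose constants do not depend on the degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Real-root preservers}
Let $\cP_n$ be the space of complex polynomials of degree at most $n$. We regard a nonzero $p\in\cP_n$ as having $n$ roots on the Riemann sphere, of which $n-\deg p$ lie at $\infty$. It is \emph{real-rooted} if its coefficients are real and its roots lie in $\Rh=\R\cup\{\infty\}$. A linear operator $T:\cP_n\to\cP_m$ with real coefficients is a \emph{real-root preserver} if it sends each real-rooted polynomial to a real-rooted polynomial or to $0$. Its \emph{symbol} is
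\begin{equation}
K(z,w)=T[(\,\cdot\,-w)^n](z).
\end{equation}
We write $\C_\pm$ for the open upper and lower half-planes.

\begin{proposition}[Borcea--Br\"and\'en {\cite[Theorem 2]{BB09}}]\label{prop:BB}
$T$ is a real-root preserver if and only if one of the following holds.
\begin{enumerate}
\item[(a)] $Tp=\ell_1(p)P+\ell_2(p)Q$, with real linear functionals $\ell_1,\ell_2$ and real-rooted $P,Q$ whose roots interlace.
\item[(b)] $K$ has no zeros in $\C_+\times\C_-$.
\item[(c)] $K$ has no zeros in $\C_+\times\C_+$.
\end{enumerate}
\end{proposition}

Campbell and Jalowy \cite[Question 3.8]{CJ} asked for the asymptotic distribution of the roots of $Tp$ when $T$ is a preserver and the degree of $p$ grows. They found it for operators commuting with $\partial_z$ or with $z\partial_z$. Those families have $O(n)$ parameters, whereas (b) has about $nm$.

In case (a) the roots of $Tp$ interlace those of a fixed polynomial, so there is nothing to determine. Case (c) becomes case (b) after the substitution $p(z)\mapsto p(-z)$. We therefore study operators of type (b).

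\subsection{The apolar form}
The \emph{apolar form} is the bilinear form on $\cP_n$ determined by $\{(\,\cdot\,-w)^n,q\}=q(w)$. If $p(x)=\prod_{i=1}^n(x-a_i)$ and $q(w)=\prod_{j=1}^n(b_j-w)$, then
\begin{equation}\label{eq:per}
\{p,q\}=\frac1{n!}\sum_{\pi\in S_n}\prod_{i=1}^n(b_{\pi(i)}-a_i).
\end{equation}
Since the polynomials $(\,\cdot\,-w)^n$ span $\cP_n$, every operator is recovered from its symbol by
\begin{equation}\label{eq:Tpair}
Tp(z)=\{p,K(z,\cdot)\}.
\end{equation}

\begin{proposition}[Grace's theorem, see \cite{RS}]\label{prop:Grace}
If the $n$ roots of $p$ lie in $\C_-$ and the $n$ roots of $q$ lie in $\C_+\cup\Rh$, then $\{p,q\}\ne0$.
\end{proposition}

Grace's theorem is the reason why condition (b) keeps the roots of $Tp$ on the real line. To locate them on the line we will need the value of $\{p,q\}$.

\subsection{Free probability}
For a probability measure $\mu$ on the Riemann sphere, set
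\begin{equation}
G_\mu(u)=\int\frac{\dd\mu(a)}{u-a},\qquad \Theta_\mu(u)=u-\frac1{G_\mu(u)},
\end{equation}
where the integrand is $0$ at $a=\infty$. Probability measures on $\Rh$ converge weakly if and only if their Cauchy transforms $G_\mu$ converge on $\C_+$.

The free additive convolution of two measures $\mu,\nu$ on $\R$ is described by \emph{subordination} \cite{Biane,BelBer}. If neither is a point mass, then for each $z\in\C_+$ there is a pair $(u,v)\in\C_+\times\C_-$ with
\begin{equation}\label{eq:subord}
G_{\mu\boxplus\nu}(z)=G_\mu(u)=G_\nu(z-v)=\frac1{u-v}.
\end{equation}
For $q(z)=\prod_{j=1}^n(z-y_j)$, the finite free convolutions $p\mapsto p\boxplus_nq$ and $p\mapsto p\boxtimes_nq$ of \cite{MSS} are the operators with symbols
\begin{equation}\label{eq:convsymbols}
q(z-w)\qquad\text{and}\qquad\prod_{j=1}^n(z-y_jw).
\end{equation}
They are of type (b) when the $y_j$ are real, respectively non-negative.

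\subsection{Summary of the results}
\begin{itemize}
\item For a sequence $T_n$ of real-root preservers, the limiting root distribution of $T_np_n$ is given by a version of \eqref{eq:subord} in which the symbol replaces $\nu$ (Theorem \ref{thm:global}). Our hypothesis on $T_n$ always holds along subsequences, and outside a degenerate case it is necessary (Corollary \ref{cor:necessary}).
\item Bounded operators that preserve monic polynomials become free affine maps (Corollary \ref{cor:affine}).
\item At regular points of the bulk we obtain Plancherel--Rotach asymptotics with error $O(1/n)$. The roots form a local lattice, whatever the fine structure of the input (Theorem \ref{thm:bulk}). At soft edges they converge to the zeros of the Airy function (Theorem \ref{thm:edge}).
\item In particular, the roots of $p_n\boxplus_nq_n$ and $p_n\boxtimes_nq_n$ have universal local behavior (Corollary \ref{cor:conv}).
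\item Our estimates do not depend on the degree, so they pass to entire functions. This gives cosine universality for high derivatives of functions that need not be even (Theorem \ref{thm:entire} and Corollary \ref{cor:FR}).
\end{itemize}

Section \ref{sec:main} states the results and Section \ref{sec:background} compares them with earlier work. The global law is proved in Section \ref{sec:global}, together with the asymptotic Grace theorem. The local laws are proved in Section \ref{sec:local} and the corollaries in Section \ref{sec:cors}.

\subsection{Notation}
We write $\Cb_\pm=\C_\pm\cup\Rh$. For nonzero $p\in\cP_n$, $\erd p$ is the uniform probability measure on its $n$ roots. The arrow $\Rightarrow$ denotes weak convergence on the sphere, and $\dd A$ is area measure on $\C$. The Laguerre--P\'olya class $\LP$ consists of the nonzero locally uniform limits of real-rooted polynomials.

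\section{Main results}\label{sec:main}

\begin{assumption}\label{ass}
The operators $T_n:\cP_n\to\cP_{m_n}$ are real-root preservers of type (b) with symbols $K_n$, and $m_n/n\to\lambda\in(0,\infty)$. The holomorphic functions
\begin{equation}
\Phi_n(z,w)=\frac1n\log\frac{K_n(z,w)}{K_n(\ii,-\ii)},\qquad\Phi_n(\ii,-\ii)=0,
\end{equation}
converge locally uniformly on $\C_+\times\C_-$ to a function $\Phi$.
\end{assumption}

We have $|\partial_z\Phi_n|\le m_n/(n\Im z)$ and $|\partial_w\Phi_n|\le1/|\Im w|$. Hence every sequence of type (b) with $m_n/n\to\lambda$ has a subsequence satisfying Assumption \ref{ass}.

We call $\Phi$ \emph{split} if $\partial_z\partial_w\Phi\equiv0$. This is the asymptotic counterpart of case (a) in Proposition \ref{prop:BB}. For $a\in\R$ put
\begin{equation}\label{eq:chi}
\chi(a)=\lim_{\eta\downarrow0}(-\ii\eta)\,\partial_w\Phi(z,a-\ii\eta),\qquad
\chi(\infty)=1-\lim_{\eta\to\infty}(-\ii\eta)\,\partial_w\Phi(z,-\ii\eta).
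\end{equation}
By Lemma \ref{lem:symbol} these limits exist, lie in $[0,1]$ and do not depend on $z$. A probability measure $\mu$ on $\Rh$ is \emph{admissible} if
\[
\mu(\{a\})+\chi(a)<1\qquad\text{whenever }\chi(a)>0 .
\]
For instance, if $T_n=\partial_z^{\lfloor tn\rfloor}$ with $0<t<1$, then $\chi(\infty)=t$ and $\chi=0$ on $\R$. Admissibility then says that the degree of the input exceeds the number of derivatives by a positive multiple of $n$.

\subsection{Results on the global distribution}

\begin{theorem}\label{thm:global}
Under Assumption \ref{ass} there is a weakly continuous map $\mu\mapsto\cT\mu$ from admissible measures to probability measures on $\Rh$, depending only on $\Phi$ and $\lambda$, with the following property. If $p_n\in\cP_n$ are real-rooted, $T_np_n\neq0$, and $\erd{p_n}\Rightarrow\mu$ with $\mu$ admissible, then
\[
\erd{T_np_n}\Rightarrow\cT\mu .
\]
The function $G=\lambda G_{\cT\mu}$ is given as follows.
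\begin{enumerate}
\item If $\Phi$ is split, then $G=\partial_z\Phi$, independently of $\mu$.
\item If $\Phi$ is not split and $\mu$ is not a point mass, then for each $z\in\C_+$ the system
\begin{equation}\label{eq:system}
G_\mu(u)=\frac1{u-v}=-\partial_w\Phi(z,v)
\end{equation}
has exactly one solution $(u(z),v(z))\in\C_+\times\C_-$, and
\begin{equation}\label{eq:G}
G(z)=\partial_z\Phi(z,v(z)).
\end{equation}
In this case $T_np_n\ne0$ holds automatically for large $n$.
\end{enumerate}
\end{theorem}

In \eqref{eq:G} and below, $\partial_z\Phi$ is the derivative in the first argument only. The value of $\cT$ at admissible point masses follows by continuity. Some admissibility condition is needed. For any bounded real sequence $c_n$, the operators $T_np(z)=p((z-c_n)/n)$ have the limit $\Phi=\log(\ii w)$, while $\erd{T_nz^n}=\delta_{c_n}$.

\begin{corollary}\label{cor:necessary}
Let $T_n$ be of type (b) with $m_n/n\to\lambda\in(0,\infty)$, and suppose that no limit point of $(\Phi_n)$ is split. Then $\Phi_n$ converges if and only if $\erd{T_np_n}$ converges for all real-rooted $p_n\in\cP_n$ such that $\erd{p_n}$ has a non-atomic limit.
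\end{corollary}

\begin{corollary}\label{cor:affine}
Let Assumption \ref{ass} hold with $m_n=n$ and $\Phi$ not split. Suppose that $T_n$ maps monic polynomials of degree $n$ to monic polynomials of degree $n$, and that the roots of $T_n[z^n]$ and $T_n[(z-1)^n]$ are uniformly bounded. Then there are self-adjoint elements $\ob\ge0$ and $\oc$ of a tracial $W^*$-probability space such that, for every compactly supported $\mu$ on $\R$,
\[
\cT\mu\ \text{ is the law of }\ \oc+\ob^{1/2}\ox\,\ob^{1/2},
\]
where $\ox$ has law $\mu$ and is free from $\{\ob,\oc\}$.
\end{corollary}

The cases $\ob=1$ and $\oc=0$ are $\boxplus$ and $\boxtimes$. In general $\ob$ and $\oc$ need be neither free nor commuting, because $\det(z-C-wB)$ is a symbol of type (b) for all real symmetric matrices $B\ge0$ and $C$.

\subsection{Results on the microscopic distribution}

\begin{definition}\label{def:regular}
A point $E\in\R$ is \emph{regular} for $(T_n)$ if there are a disc $U$ centered at $E$ and $c>0$ such that, for all large $n$,
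\begin{equation}\label{eq:regular}
K_n(z,w)\ne0\qquad\text{for }z\in U,\ w\in\C_-,\ \Im z>-c\,\frac{|\Im w|}{1+|w|^2}.
\end{equation}
\end{definition}

This is a condition on the operators alone. Every point is regular for $\boxplus_n$, and every nonzero point is regular for $\boxtimes_n$.

The partial derivatives of $\Phi_n$ are locally uniformly bounded on the domain in \eqref{eq:regular}, so they converge there by Vitali's theorem. At a regular point, $K_n(E,\cdot)$ is therefore real-rooted and $\erd{K_n(E,\cdot)}$ converges to the measure $\nu_E$ on $\Rh$ with Cauchy transform $\partial_w\Phi(E,\cdot)$. Set
\begin{equation}
\cR=\{E\text{ regular}:\ \mu(\{a\})+\nu_E(\{a\})<1\text{ for all }a\in\Rh\}.
\end{equation}
We also write \eqref{eq:system} as the fixed point equation $F(z,u)=u$, where
\begin{equation}\label{eq:F}
F(z,u)=v-\frac1{\partial_w\Phi(z,v)},\qquad v=\Theta_\mu(u).
\end{equation}
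The function $F_n$ is defined in the same way from $\erd{p_n}$ and $\Phi_n$.

\begin{theorem}\label{thm:bulk}
In the setting of Theorem \ref{thm:global}(2), the set $\cR$ is open and $\lambda\cT\mu$ has a continuous density $\varrho$ on it. Let $E\in\cR$ with $\varrho(E)>0$. Then $G$ continues analytically across an interval $I$ around $E$, and the following hold uniformly for $x\in I$ as $n\to\infty$.
\begin{enumerate}
\item The equation $F_n(x,u)=u$ has a solution $u_n\in\C_+$. With $v_n=\Theta_{\erd{p_n}}(u_n)$ and $\kappa_n=\partial_uF_n(x,u_n)$,
\begin{equation}\label{eq:PR}
T_np_n(x)=2\Re\left[\frac{p_n(u_n)K_n(x,v_n)}{(u_n-v_n)^n}\left(\frac1{\sqrt{1-\kappa_n}}+O\Big(\frac1n\Big)\right)\right].
\end{equation}
\item There are $C_n(x)>0$ and $\vartheta_n(x)\in\R$ such that, locally uniformly in $s\in\C$,
\begin{equation}\label{eq:cos}
\frac{T_np_n(x+s/n)}{C_n(x)}-e^{s\Re G(x)}\cos\big(\vartheta_n(x)+\pi\varrho(x)s\big)\longrightarrow0.
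\end{equation}
\item The roots of $T_np_n$ in $I$ are simple. If $x^-<x<x^+$ are consecutive roots, then
\begin{equation}\label{eq:gaps}
x^+-x=\frac{1+o(1)}{n\varrho(x)},\qquad\frac{x^+-x}{x-x^-}=1+O\Big(\frac1n\Big).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
No rate of convergence and no local regularity is required of the roots of $p_n$. Neither condition in the definition of $\cR$ can be omitted. If $T_n$ ends with multiplication by a real-rooted polynomial, then the roots of that polynomial survive, and regularity fails at their limit points. The identity operator has $\nu_E=\delta_E$ and violates the condition on atoms.
\end{remark}

At an edge of the bulk, the solution of $F(z,u)=u$ generically has a square root branch point. We make this the definition.

\begin{definition}\label{def:edge}
A point $E\in\R$ is a \emph{soft edge} if there are real numbers $u_0\ne v_0$ with the following properties.
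\begin{enumerate}
\item[(i)] For large $n$, $p_n$ has no zeros in a fixed neighborhood of $u_0$, and $K_n$ has none in a fixed complex neighborhood of $(E,v_0)$. By Vitali's theorem, $G_{\erd{p_n}}$ and the derivatives of $\Phi_n$ then converge in these neighborhoods.
\item[(ii)] The pair $(u_0,v_0)$ solves \eqref{eq:system} at $z=E$.
\item[(iii)] At $(E,u_0)$ we have $\partial_uF=1$, $\partial_u^2F\ne0$ and $\partial_zF\ne0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:edge}
Let Assumption \ref{ass} hold, let $p_n\in\cP_n$ be real-rooted with $\erd{p_n}\Rightarrow\mu$, and let $E$ be a soft edge. Define $\sigma\in\R\setminus\{0\}$ by
\begin{equation}\label{eq:sigma}
\sigma^3=-\frac{(u_0-v_0)^4\,\partial_u^2F(E,u_0)}{2\,\Theta_\mu'(u_0)^2\,\partial_zF(E,u_0)^3}.
\end{equation}
Then there are real $E_n\to E$, $g_n\to\partial_z\Phi(E,v_0)$ and $C_n\neq0$ such that
\[
C_n^{-1}e^{-n^{1/3}g_n\sigma s}\,T_np_n\big(E_n+\sigma sn^{-2/3}\big)\longrightarrow\Ai(s)
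\]
locally uniformly in $s\in\C$.
\end{theorem}

We do not treat hard edges or cusps. For the finite free convolutions our hypotheses become explicit.

\begin{corollary}\label{cor:conv}
Let $p_n,q_n$ be monic and real-rooted of degree $n$. Suppose that $\erd{p_n}\Rightarrow\mu$ and $\erd{q_n}\Rightarrow\nu$, where $\mu,\nu$ are probability measures on $\R$ and neither is a point mass.
\begin{enumerate}
\item The conclusions of Theorem \ref{thm:bulk} hold for $p_n\boxplus_nq_n$ at every point of positive density of $\mu\boxplus\nu$ outside the finite set $\{a+b:\mu(\{a\})+\nu(\{b\})\ge1\}$. If $\mu\boxplus\nu$ has no atoms, then for all but $o(n)$ roots the ratio of the two adjacent gaps is $1+o(1)$.
\item If $p_n$ and $q_n$ have positive roots, the same holds for $p_n\boxtimes_nq_n$ and $\mu\boxtimes\nu$, with exceptional set $\{0\}\cup\{ab:\mu(\{a\})+\nu(\{b\})\ge1\}$.
\item Suppose that the largest roots of $p_n$ and $q_n$ converge to $a_+=\max\supp\mu<\infty$ and $b_+=\max\supp\nu<\infty$. Suppose also that $\mu(\{a_+\})=\nu(\{b_+\})=0$ and
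\[
\int\frac{\dd\mu(a)}{(a_+-a)^2}=\int\frac{\dd\nu(b)}{(b_+-b)^2}=\infty .
\]
Then there are $\sigma>0$ and a convergent sequence $E_n$ such that, for each fixed $j$, the $j$-th largest root of $p_n\boxplus_nq_n$ is $E_n+(\sigma\mathfrak a_j+o(1))n^{-2/3}$. Here $\mathfrak a_1>\mathfrak a_2>\cdots$ are the zeros of $\Ai$.
\end{enumerate}
\end{corollary}

\subsection{Results for entire functions}
The next theorem allows any number $k\to\infty$ of derivatives, however small compared with the degree. The degree may also be infinite.

\begin{theorem}\label{thm:entire}
Let $f_k\in\LP$, and suppose that $f_k'/(kf_k)\to g$ locally uniformly on $\C_+$ along a sequence of integers $k\to\infty$. Suppose that $ug(u)\not\equiv1$, and that $u_0g(u_0)=1$ for some $u_0\in\C_+$. Then there are $C_k>0$ and $\vartheta_k\in\R$ such that, locally uniformly in $s\in\C$,
\[
C_k^{-1}f_k^{(k)}(s/k)-e^{s\Re g(u_0)}\cos\big(\vartheta_k+s\Im g(u_0)\big)\longrightarrow0.
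\]
\end{theorem}

For $f\in\LP$, let $N_+(r)$ and $N_-(r)$ count its zeros in $(0,r]$ and $[-r,0)$, and put $N=N_++N_-$. Recall that $N$ is \emph{regularly varying} of index $\rho$ if $N(xr)/N(r)\to x^\rho$ as $r\to\infty$, for all $x>0$.

\begin{corollary}\label{cor:FR}
Let $f\in\LP$. Suppose that $N_+\sim N_-$, that $N$ is regularly varying of index $\rho\in(0,2)$, and that
\begin{equation}\label{eq:balance}
\frac{f'(\ii r)}{f(\ii r)}=O\Big(\frac{N(r)}r\Big),\qquad r\to\infty.
\end{equation}
Then there are real $A_k,B_k,\ell_k,D_k$ with $|D_k|\le\ell_k$ such that
\[
A_ke^{B_kz}f^{(k)}(\ell_kz+D_k)\longrightarrow\cos\pi z
\]
locally uniformly on $\C$. Condition \eqref{eq:balance} is automatic if $f$ has order $\rho\ne1$, or if $f$ is even of order less than $2$. It is also automatic if $f$ has exponential type and $N_\pm(r)\sim r/\ell$, and then $\ell_k\to\ell$.
\end{corollary}

\subsection{Outline of the proofs}
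By \eqref{eq:Tpair}, everything depends on evaluating $\{p,q\}$. We write it as an integral over the Riemann sphere of $p(X)q(Y)/(X-Y)^n$, where $Y$ is the antipode of $X$. The apolar form is M\"obius invariant, so we may choose which round metric defines the antipode.

The critical points $(u,v)$ of $p(u)q(v)/(u-v)^n$ are the solutions of a subordination system. We choose a metric in which the solution $(u,v)\in\C_+\times\C_-$ is an antipodal pair. The inequality of arithmetic and geometric means then shows that the integrand has its largest modulus at $X=u$. No global contour of steepest descent has to be constructed.

For $z\in\C_+$ and a non-split symbol this is the only peak, which gives Theorem \ref{thm:global}. For $z$ in the bulk there is a second peak at $X=\bar u$, and the two produce the cosine. At a soft edge they merge and produce the Airy function.

\section{Expanded background and related work}\label{sec:background}

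\subsection{Finite free probability}
The convergence of $\boxplus_n$ to $\boxplus$ goes back to Marcus \cite{Marcus} and Arizmendi and Perales \cite{AP}. We use two later forms of such results, and only to name the limits in Corollary \ref{cor:conv}. If $\erd{p_n}\Rightarrow\mu$ and $\erd{q_n}\Rightarrow\nu$ on $\R$, then $\erd{p_n\boxplus_nq_n}\Rightarrow\mu\boxplus\nu$ for real roots \cite[Theorem 1.3]{Fujie}, and $\erd{p_n\boxtimes_nq_n}\Rightarrow\mu\boxtimes\nu$ for positive roots \cite[Proposition 10.1]{AFPU}. Repeated differentiation and related flows are treated in \cite{HK,JKM}.

The closest earlier work is that of Campbell and Jalowy \cite{CJ}. They compute the limiting root distribution of the Appell polynomials $A_n=f_n(\partial_z)z^n$, and pass to general inputs through $\boxplus_n$ and $\boxtimes_n$. A general preserver has no such convolution structure. The symbol of $f_n(\partial_z)$ is $A_n(z-w)$, so their main theorem identifies $\Phi$ for these operators. We do not reprove it, and we do not consider the slightly complex roots that they allow.

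\subsection{Microscopic results}
Local asymptotics have been known for special operators that are given by a single contour integral. Gorin and Kleptsyn \cite{GK} treat the bulk and the edge for repeated differentiation of a polynomial. Campbell and Jalowy \cite[Theorem 2.7]{CJ} obtain the cosine law for $f_n(\partial_z)z^n$. Corollary \ref{cor:conv} gives it for $f_n(\partial_z)p_n=p_n\boxplus_nA_n$ when $f_n\in\LP$ and neither limiting measure is a point mass.

Gorin and Marcus \cite{GM} identified $\boxplus_n$ as the addition of random matrices at inverse temperature $\beta=\infty$. Corollary \ref{cor:conv} is thus the zero temperature counterpart of the universality theorems of Che and Landon \cite{CL} in the bulk and of Ji and Park \cite{JP} at the edge. For general $\beta$, Keating and Xu \cite{KX} treat the edge for sums of Gaussian and Laguerre ensembles.

Cosine universality was formulated by Farmer and Rhoades \cite{FR}. Berry \cite{Berry} studied the phenomenon by saddle point heuristics. Pemantle and Subramanian \cite{PS} pointed out a gap in \cite{FR} and proved the statement for Poisson zeros. Campbell, O'Rourke and Renfrew \cite{COR} proved it for even functions with regularly varying $N$. Corollary \ref{cor:FR} removes evenness. It leaves open the case where \eqref{eq:balance} fails.

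\subsection{Sources of the method}
The use of \eqref{eq:Tpair} together with M\"obius invariance is emphasized by Leake \cite{Leake}. The integral over the sphere is the classical formula for the $\mathrm{SU}(2)$-invariant inner product, as in the theory of spin coherent states \cite{Perelomov}. Treating subordination as a fixed point problem is due to Belinschi and Bercovici \cite{BelBer}. The analysis of boundary points in Lemma \ref{lem:saddle} parallels Belinschi's work \cite{Belinschi} on the regularity of $\boxplus$.

A determinantal correction like our factor $(1-\kappa)^{-1/2}$ occurs in McCullagh's approximation of permanents of positive matrices \cite{McCullagh}. Bounding $\prod|1+A_ix|$ for centered $A_i$ by the inequality of the means is a known device in the study of permanents; see Roos \cite{Roos}. The additional points here are that subordination supplies the right centering for complex entries, and that the estimate survives in the oscillatory case.

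The centering argument in Corollary \ref{cor:affine} follows Haagerup \cite{Haagerup}. Lemma \ref{lem:normal} is a classical fact in the spirit of Korevaar and Loewner \cite{KL}.

\section{The proof of Theorem \ref{thm:global}}\label{sec:global}

Let $\mu$ and $\nu$ be probability measures on $\Cb_-$ and $\Cb_+$ respectively. For distinct $u,v\in\C$ define
\begin{equation}
\alpha(a)=\frac{v-a}{u-a}=1-\frac{u-v}{u-a},\qquad\beta(b)=\frac{u-b}{v-b}=1+\frac{u-v}{v-b}.
\end{equation}
A \emph{saddle} of $(\mu,\nu)$ is a pair $(u,v)\in\C_+\times\C_-$ with $\int\alpha\,\dd\mu=\int\beta\,\dd\nu=0$. Equivalently,
\[
G_\mu(u)=\frac1{u-v}=-G_\nu(v),\qquad\text{that is,}\qquad v=\Theta_\mu(u),\quad u=\Theta_\nu(v).
\]
At a saddle $\Theta_\mu'(u)=1-\int(1-\alpha)^2\dd\mu=-\int\alpha^2\dd\mu$, and likewise for $\nu$. Hence
\begin{equation}
\kappa:=\int\alpha^2\,\dd\mu\int\beta^2\,\dd\nu=(\Theta_\nu\circ\Theta_\mu)'(u).
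\end{equation}
Multiplying $a(1-\alpha)=v-u\alpha$ by $1-\bar\alpha$ and taking imaginary parts gives
\begin{equation}\label{eq:ward}
\Im v+|\alpha|^2\Im u-\Im\big((u-\bar v)\alpha\big)=|1-\alpha|^2\Im a,
\end{equation}
where the right side is $0$ at $a=\infty$. The same identity holds for $\beta$ with $u$ and $v$ exchanged. So at a saddle, with $h=\Im u/|\Im v|$,
\begin{equation}\label{eq:S}
S_1:=h\int|\alpha|^2\dd\mu\le1,\qquad S_2:=h^{-1}\int|\beta|^2\dd\nu\le1.
\end{equation}
Moreover $S_1=1$ exactly when $\mu(\C_-)=0$, and $S_2=1$ exactly when $\nu(\C_+)=0$. Note that $|\kappa|\le S_1S_2$.

\begin{lemma}\label{lem:saddle}
Suppose that $\mu(\{a\})+\nu(\{a\})<1$ for all $a\in\Rh$.
\begin{enumerate}
\item Let $\mu_k\Rightarrow\mu$ and $\nu_k\Rightarrow\nu$, and let $(u_k,v_k)$ be saddles of $(\mu_k,\nu_k)$ that converge on the sphere to $(u,v)$. Then either $(u,v)$ is a saddle of $(\mu,\nu)$, or $u,v$ are distinct points of $\Rh$ and $\mu(\C_-)=\nu(\C_+)=0$.
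\item The pair $(\mu,\nu)$ has at most one saddle, and $\kappa\ne1$ there. A saddle exists if $\mu(\C_-)+\nu(\C_+)>0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:symbol}
Let Assumption \ref{ass} hold, let $z\in\C_+$, and let $\nu$ be a weak limit point of $\erd{K_n(z,\cdot)}$. Then $G_\nu=\partial_w\Phi(z,\cdot)$ on $\C_-$. For $a\in\Rh$ we have $\nu(\{a\})=\chi(a)$, and this number does not depend on $z$. If $\Phi$ is not split, then $\nu(\C_+)>0$.
\end{lemma}

\begin{lemma}\label{lem:lipschitz}
Let $T$ be of type (b). Let $p,\tilde p\in\cP_n$ have their roots in $\Cb_-$ and share $n-k$ of them. If $Tp$ and $T\tilde p$ are nonzero, then they have no zeros in $\C_+$, and
\[
\left|\frac{(Tp)'(z)}{Tp(z)}-\frac{(T\tilde p)'(z)}{T\tilde p(z)}\right|\le\frac{2k}{\Im z},\qquad z\in\C_+ .
\]
\end{lemma}

The following is our asymptotic form of Grace's theorem. Square roots are principal.

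\begin{theorem}\label{thm:Grace}
Let $p,q\in\cP_n$ have roots $a_i\in\Cb_-$ and $b_j\in\Cb_+$, and let $(u,v)$ be a saddle of $(\erd p,\erd q)$. Write $\alpha_i=\alpha(a_i)$, $\beta_j=\beta(b_j)$ and
\[
Z=\frac{p(u)q(v)}{(u-v)^n},\qquad\delta^2=\frac1n\max_{i,j}\big\{1,\ h|\alpha_i|^2,\ h^{-1}|\beta_j|^2\big\}.
\]
Let $0<\eps<1$.
\begin{enumerate}
\item If $S_1S_2\le1-\eps$, then $\{p,q\}=Z\big((1-\kappa)^{-1/2}+O(\delta^2)\big)$.
\item If $p$ and $q$ are real-rooted and $|1-\kappa|\ge\eps$, then $\{p,q\}=2\Re\big[Z\big((1-\kappa)^{-1/2}+O(\delta^2)\big)\big]$.
\end{enumerate}
The implied constants depend only on $\eps$.
\end{theorem}

We will repeatedly use the following stability of saddles. Suppose that $\erd{p_n}\Rightarrow\mu$ and that \eqref{eq:system} has a solution $(u_0,v_0)\in\C_+\times\C_-$ at $z=z_0$ with $\kappa\ne1$. Suppose also that the derivatives of $\Phi_n$ converge near $(z_0,v_0)$. Then $F_n\to F$ near $(z_0,u_0)$, and $u_0$ is a simple zero of $F(z_0,u)-u$. By Rouch\'e's theorem, for large $n$ and $z$ in a fixed neighborhood of $z_0$, the equation $F_n(z,u)=u$ has a holomorphic solution $u_n(z)$. It converges uniformly to a solution of $F(z,u)=u$. Put
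\begin{equation}\label{eq:Zn}
v_n(z)=\Theta_{\erd{p_n}}(u_n(z)),\qquad Z_n(z)=\frac{p_n(u_n(z))K_n(z,v_n(z))}{(u_n(z)-v_n(z))^n}.
\end{equation}
The saddle equations say that this quotient is stationary in $u$ and $v$. Therefore
\begin{equation}\label{eq:Zn'}
\frac{Z_n'(z)}{Z_n(z)}=n\,\partial_z\Phi_n(z,v_n(z)).
\end{equation}
Since $(u_n,v_n)$ stays in a compact subset of $\C_+\times\C_-$, we have $\delta^2=O(1/n)$ when Theorem \ref{thm:Grace} is applied to $p_n$ and $K_n(z,\cdot)$.

\begin{proof}[Proof of Theorem \ref{thm:global}]
We first allow $p_n$ to have roots in $\Cb_-$. Suppose that $\erd{p_n}\Rightarrow\mu$, that $\mu(\{a\})+\chi(a)<1$ for all $a\in\Rh$, and that either $\mu(\C_-)>0$ or $\Phi$ is not split. By Lemmas \ref{lem:saddle} and \ref{lem:symbol}, \eqref{eq:system} has a unique solution in $\C_+\times\C_-$ for each $z\in\C_+$, and $\kappa\ne1$ there. We claim that $T_np_n\ne0$ for large $n$ and that
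\begin{equation}\label{eq:claim}
\frac1n\frac{(T_np_n)'(z)}{T_np_n(z)}\longrightarrow\partial_z\Phi(z,v(z)),\qquad z\in\C_+.
\end{equation}

Fix $z_0\in\C_+$ and form \eqref{eq:Zn} near $z_0$. For fixed $z$ near $z_0$, every limit point of $S_1S_2$ is the corresponding quantity for $(\mu,\nu)$, with $\nu$ as in Lemma \ref{lem:symbol}. Hence $\limsup S_1S_2<1$. By \eqref{eq:Tpair} and Theorem \ref{thm:Grace}(1), $T_np_n(z)/Z_n(z)$ has a finite nonzero limit.

In particular $T_np_n\ne0$, so it has no zeros in $\C_+$ by Lemma \ref{lem:lipschitz}. The harmonic functions $n^{-1}\log|T_np_n/Z_n|$ thus have uniformly bounded gradients near $z_0$ and tend to $0$ pointwise. They therefore tend to $0$ locally uniformly, and so do their gradients. Now \eqref{eq:claim} follows from \eqref{eq:Zn'}.

An admissible measure that is not a point mass satisfies $\mu(\{a\})+\chi(a)<1$ for all $a$. So \eqref{eq:claim} contains assertion (2).

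Now let $\Phi$ be arbitrary, and let $p_n$ and $\mu$ be as in the theorem. For an integer $\ell\ge2$, list the roots of $p_n$ in increasing order and move every $\ell$-th root to $-\ii$. The root distributions of the new polynomials converge to
\[
\mu_\ell=(1-1/\ell)\mu+\ell^{-1}\delta_{-\ii}.
\]
By admissibility, \eqref{eq:claim} applies to them. Let $v^{(\ell)}(z)$ be the solution that belongs to $\mu_\ell$. Lemma \ref{lem:lipschitz} gives
\[
\limsup_{n\to\infty}\left|\frac1n\frac{(T_np_n)'(z)}{T_np_n(z)}-\partial_z\Phi(z,v^{(\ell)}(z))\right|\le\frac2{\ell\Im z}.
\]
Since $\ell$ is arbitrary, $\frac{m_n}nG_{\erd{T_np_n}}(z)$ converges, and its limit is $\lim_{\ell}\partial_z\Phi(z,v^{(\ell)}(z))$. This limit depends only on $\Phi$ and $\mu$, and it defines $\cT\mu$. If $\Phi$ is split, then $\partial_z\Phi$ does not depend on $w$, which gives (1).

It remains to prove continuity. Real-rooted polynomials with simple roots form an open set of real polynomials, and $\ker T_n$ is a proper subspace. So every measure on $\Rh$ is the limit of $\erd{p_n}$ for some real-rooted $p_n\notin\ker T_n$. Given admissible measures $\mu^{(k)}\Rightarrow\mu$, choose such polynomials $p_n^{(k)}$ for each $k$. Let $k(n)$ run through all positive integers sufficiently slowly. Then $\erd{p_n^{(k(n))}}\Rightarrow\mu$, and the weak distance between $\erd{T_np_n^{(k(n))}}$ and $\cT\mu^{(k(n))}$ tends to $0$. Hence $\cT\mu^{(k)}\Rightarrow\cT\mu$.
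\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:saddle}]
(1) A M\"obius automorphism of $\C_+$ multiplies $\alpha$ and $\beta$ by constants, so it carries saddles to saddles. We may therefore assume that $u$ and $v$ are finite. Write $\alpha_k,\beta_k,h_k$ for the quantities attached to $(u_k,v_k)$.

If $u\in\C_+$, then $\alpha_k\to\alpha$ uniformly on $\Cb_-$, and \eqref{eq:S} gives $\int|\alpha|^2\dd\mu\le|\Im v|/\Im u$. A real $v$ would force $\mu=\delta_v$, which is excluded. So $v\in\C_-$, and the saddle equations pass to the limit. The case $v\in\C_-$ is symmetric. It remains to consider real $u$ and $v$.

Suppose that $u=v$, and let $V$ be a closed neighborhood of this point. Outside $V$ we have $1-\alpha_k\to0$ uniformly. Also $\int(1-\alpha_k)\dd\mu_k=1$ and $\int|1-\alpha_k|^2\dd\mu_k\le1+h_k^{-1}$. The Cauchy--Schwarz inequality on $V$, and the same argument for $\beta_k$, give
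\[
\mu_k(V)\ge\frac{h_k}{1+h_k}-o(1),\qquad\nu_k(V)\ge\frac1{1+h_k}-o(1).
\]
Thus $\mu(V)+\nu(V)\ge1$. Shrinking $V$ contradicts the hypothesis.

So $u\ne v$, and
\[
\int\frac{|\Im a|}{|u_k-a|^2}\,\dd\mu_k(a)\le|\Im G_{\mu_k}(u_k)|=\Big|\Im\frac1{u_k-v_k}\Big|\longrightarrow0.
\]
Hence $\mu(\C_-)=0$. In the same way $\nu(\C_+)=0$.

(2) Neither measure is a point mass on $\Rh$. Integrating \eqref{eq:ward} with $v=\Theta_\mu(u)$ therefore shows that $\Theta_\mu$ maps $\C_+$ into $\C_-$. Similarly $\Theta_\nu$ maps $\C_-$ into $\C_+$. Saddles correspond to fixed points of the self-map $\Theta_\nu\circ\Theta_\mu$ of $\C_+$.

If this map has two fixed points, or one with derivative $1$, then it is the identity by Schwarz's lemma. In that case $\Theta_\mu$ preserves hyperbolic distances, so it is a M\"obius map of $\C_+$ onto $\C_-$. It reverses the orientation of $\Rh$ and hence fixes some $a\in\Rh$. The saddles $(u,\Theta_\mu(u))$ tend to $(a,a)$ as $u\to a$, contrary to (1).

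For existence, approximate $\mu$ and $\nu$ by measures $\mu_k$ and $\nu_k$ supported in closed discs $D_k^-\subset\C_-$ and $D_k^+\subset\C_+$. For $u\in\C_+$ the set $\{1/(u-a):a\in D_k^-\}$ is convex, so $\Theta_{\mu_k}(u)\in D_k^-$. Likewise $\Theta_{\nu_k}(\C_-)\subset D_k^+$. Brouwer's theorem gives a saddle of $(\mu_k,\nu_k)$. By (1), any limit point of these saddles is a saddle of $(\mu,\nu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:symbol}]
The roots of $K_n(z,\cdot)$ lie in $\Cb_+$, and their Cauchy transform is $\partial_w\Phi_n(z,\cdot)$. This gives the first assertion. By dominated convergence, the limits \eqref{eq:chi} equal $\nu(\{a\})$. As functions of $z$ they are real-valued, and they are pointwise limits of uniformly bounded holomorphic functions. So they are constant.

Suppose that along a subsequence $\erd{K_n(z_0,\cdot)}\Rightarrow\nu$ with $\nu(\C_+)=0$. On $\C_+\times\C_+$ write
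\[
\frac1n\log\left|\frac{K_n(z,w)}{K_n(\ii,-\ii)}\right|=\Re\Phi_n(z,\bar w)-\psi_n(z,w),\qquad
\psi_n(z,w)=\int\log\left|\frac{\bar w-b}{w-b}\right|\dd\erd{K_n(z,\cdot)}(b)\ge0.
\]
The left side is plurisubharmonic. So for a closed disc $B\subset\C_+$, the function $z\mapsto\int_B\psi_n(z,w)\dd A(w)$ is non-negative and superharmonic.

Its value at $z_0$ tends to $0$, because $b\mapsto\int_B\log|(\bar w-b)/(w-b)|\,\dd A(w)$ is continuous on $\Cb_+$ and vanishes on $\Rh$. Map $(\C_+,z_0)$ conformally to the unit disc and its center, and apply the mean value inequality. It follows that $\psi_n\to0$ in $L^1_{\rm loc}(\C_+\times\C_+)$.

Hence the smooth function $\Re\Phi(z,\bar w)$ is plurisubharmonic. Its Levi matrix has zero diagonal and off-diagonal entry $\frac12(\partial_z\partial_w\Phi)(z,\bar w)$. Being positive semidefinite, it vanishes. So $\Phi$ is split.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lipschitz}]
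By approximation and Hurwitz's theorem, we may assume that $p$ and $\tilde p$ are monic with all $n$ roots in $\C_-$. Then $Tp$ and $T\tilde p$ have no zeros in $\C_+$, by \eqref{eq:Tpair} and Proposition \ref{prop:Grace}. Changing one root at a time, we may assume that $k=1$.

For $t\ge0$ the polynomial $p+t\tilde p$ also has its roots in $\C_-$. So $\varphi=Tp/T\tilde p$ omits $(-\infty,0]$ on $\C_+$, and $\sqrt\varphi$ takes values in the right half-plane. The Schwarz--Pick inequality for $\sqrt\varphi$ gives $|\varphi'/\varphi|\le2/\Im z$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:Grace}}
We begin with an identity that holds for any distinct $u,v\in\C$ with $p(u)q(v)\ne0$. Substitute
\[
b-a=\frac{(u-a)(b-v)}{u-v}\,\big(1-\alpha(a)\beta(b)\big)
\]
into \eqref{eq:per}. With $e_k$ the elementary symmetric polynomials, this gives
\[
\{p,q\}=Z\sum_{k=0}^n(-1)^k\binom nk^{-1}e_k(\alpha_1,\dots,\alpha_n)\,e_k(\beta_1,\dots,\beta_n).
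\]
Roots at $\infty$ are covered by continuity. For $0\le k,l\le n$, the beta integral gives
\[
\frac{n+1}\pi\int_\C\frac{x^k\bar x^l}{(1+|x|^2)^{n+2}}\,\dd A(x)=\mathbf 1_{k=l}\binom nk^{-1}.
\]
Hence, for every $r\in\C\setminus\{0\}$,
\begin{equation}\label{eq:sphere}
\{p,q\}=Z\,\frac{n+1}\pi\int_\C\frac{W(x)\,\dd A(x)}{(1+|x|^2)^2},\qquad
W(x)=\frac{\prod_i(1+r\alpha_ix)\prod_j(1-r^{-1}\beta_j\bar x)}{(1+|x|^2)^n}.
\end{equation}

Now let $(u,v)$ be the saddle. The theorem is unaffected by real translations and positive dilations. Move the point where the segment $[u,v]$ meets $\R$ to the origin, and dilate so that $|uv|=1$. Then $v=-1/\bar u$ and $h=|u|^2$. Take $r=-\bar u$, $A_i=r\alpha_i$ and $B_j=-\overline{\beta_j/r}$, so that
\[
W(x)=(1+|x|^2)^{-n}\prod_i(1+A_ix)\prod_j\overline{(1+B_jx)}.
\]
These numbers satisfy
\[
\sum A_i=\sum B_j=0,\qquad\sum|A_i|^2=nS_1,\qquad\sum|B_j|^2=nS_2,\qquad|A_i|,|B_j|\le\delta\sqrt n,
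\]
and $n^{-1/2}\le\delta\le1$.

Put $m_A=\frac1n\sum A_i^2$ and $m_B=\frac1n\sum B_j^2$. Then $|m_A|,|m_B|\le1$ and $\kappa=m_A\overline{m_B}$. In both cases of the theorem $|1-\kappa|\ge\eps$. Since $|m_A|^2+|m_B|^2\le1+|\kappa|^2$, we have $|m_A+m_B|^2\le|1+\kappa|^2\le4-|1-\kappa|^2$. Thus
\begin{equation}\label{eq:mAB}
|m_A+m_B|\le2-\eps^2/4.
\end{equation}

Write $y=\sqrt n\,x$, and let $c$ denote positive constants depending only on $\eps$. In each case we will reduce \eqref{eq:sphere} to an integral over a set $\mathcal D$ such that
\begin{equation}\label{eq:decay}
\mathcal D\supset\{|y|\le c/\delta\},\qquad|W(x)|\le\exp\Big(-\frac{c|y|^2}{1+\delta|y|}\Big)\quad\text{on }\mathcal D.
\end{equation}

\emph{Case (1).} The inequality of the means gives $\prod|1+A_ix|^2\le(1+S_1|x|^2)^n$, and similarly for the $B_j$. Since $2-S_1-S_2\ge1-S_1S_2\ge\eps$,
\[
|W(x)|^2\le\exp\Big(-\frac{\eps n|x|^2}{1+|x|^2}\Big).
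\]
So \eqref{eq:decay} holds with $\mathcal D$ the unit disc. The exterior of $\mathcal D$ contributes at most $(n+1)e^{-\eps n/4}=O(\delta^2)$ to $\{p,q\}/Z$.

\emph{Case (2).} Let $X=(u+x)/(1-\bar ux)$ and $Y=-1/\bar X$. Direct computation gives
\begin{gather*}
\prod_i(1+r\alpha_ix)=(1+rx)^n\frac{p(X)}{p(u)},\qquad
\prod_j(1-r^{-1}\beta_j\bar x)=(1-\bar x/r)^n\frac{q(Y)}{q(v)},\\
X-Y=\frac{(u-v)(1+|x|^2)}{(1+rx)(1-\bar x/r)}.
\end{gather*}
Hence $ZW(x)=p(X)q(Y)/(X-Y)^n$. The map $x\mapsto X$ is a rotation of the sphere, so it preserves the measure in \eqref{eq:sphere}. Because $p$ and $q$ are real, replacing $X$ by $\bar X$ conjugates $ZW$. Thus $\{p,q\}$ is twice the real part of the contribution of the hemisphere
\[
\mathcal D=\{\Im X>0\}=\{|x|^2<1+2\Re(\bar\omega x)\},\qquad\omega=\frac{\ii(1+u^2)}{2\Im u}.
\]

Let $\zeta$ run over the $2n$ numbers $A_i,B_j$. At $x=-1/\zeta$ we have $X=a_i$ or $Y=b_j$, so this point lies on $\partial\mathcal D$. That is,
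\begin{equation}\label{eq:circle}
|\zeta|^2-1=2\Re(\omega\zeta).
\end{equation}
Consequently
\[
|W(x)|^2=\prod_\zeta\frac{|1+\zeta x|^2}{1+|x|^2}=\prod_\zeta\big(1+2\Re(\zeta\xi)\big),\qquad\xi=\frac{x(1+\omega\bar x)}{1+|x|^2}.
\]
Here $S_1=S_2=1$. So for every $\xi\in\C$ we have $\sum_\zeta\Re(\zeta\xi)=0$ and, by \eqref{eq:mAB},
\begin{equation}\label{eq:quad}
\sum_\zeta\big(2\Re(\zeta\xi)\big)^2=4n|\xi|^2+2n\Re\big((m_A+m_B)\xi^2\big)\ge\frac{\eps^2}2n|\xi|^2.
\end{equation}
The inequality $\log(1+t)\le t-t^2/(2+2|t|)$, valid for $t\ge-1$, now yields
\[
\log|W(x)|^2\le-\frac{\eps^2n|\xi|^2}{4(1+2\delta\sqrt n|\xi|)}.
\]
On $\mathcal D$ we have $\Re(1+\omega\bar x)>(1+|x|^2)/2$, so $|\xi|\ge|x|/2$. This proves the bound on $W$ in \eqref{eq:decay}.

Next, \eqref{eq:quad} with $\xi=\omega$ and \eqref{eq:circle} give
\[
\frac{\eps^2}2n|\omega|^2\le\sum_\zeta(|\zeta|^2-1)^2\le\sum_\zeta|\zeta|^4\le2n^2\delta^2 .
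\]
So $|\omega|\le2\delta\sqrt n/\eps$. Since $\mathcal D$ contains the disc $|x|<1/(1+2|\omega|)$, the inclusion in \eqref{eq:decay} follows.

\emph{The integral over $\mathcal D$.} Let $c_0$ be a small constant depending on $\eps$. By \eqref{eq:decay}, the part of $\mathcal D$ where $|y|>c_0/\delta$ contributes $O(\int e^{-c|y|/\delta}\dd A(y))=O(\delta^2)$. For $|y|\le c_0/\delta$, expanding the logarithms gives
\[
\log W=-Q(y)+P(y)+O(\delta^2|y|^4),\qquad Q(y)=|y|^2+\tfrac12m_Ay^2+\tfrac12\overline{m_B}\,\bar y^2,
\]
where $P$ is an odd cubic form with $|P(y)|\le\delta|y|^3$. By \eqref{eq:mAB}, $\Re Q\ge\eps^2|y|^2/8$. If $c_0$ is small enough, it follows that
\[
\frac{n+1}n\,\frac{W(x)}{(1+|x|^2)^2}=e^{-Q(y)}\big(1+P(y)\big)+O\big(\delta^2(1+|y|^6)e^{-\eps^2|y|^2/16}\big).
\]
The term $e^{-Q}P$ is odd and integrates to zero. Therefore
\[
\frac{n+1}\pi\int_{\mathcal D}\frac{W(x)\,\dd A(x)}{(1+|x|^2)^2}=\frac1\pi\int_\C e^{-Q(y)}\dd A(y)+O(\delta^2).
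\]

To evaluate the Gaussian integral, replace $(m_A,m_B)$ by $(tm_A,tm_B)$. For small $t$, termwise integration gives $\sum_k\binom{2k}k(t^2\kappa/4)^k=(1-t^2\kappa)^{-1/2}$. Both sides are analytic in $t$ near $[0,1]$, so the value at $t=1$ is $(1-\kappa)^{-1/2}$. \qed

\section{Proofs of the microscopic results}\label{sec:local}

The following lemma lets us work on the real line.

\begin{lemma}\label{lem:normal}
If $\varphi_n\in\LP$ converge locally uniformly on $\R$ to an entire function $\varphi\not\equiv0$, then they converge locally uniformly on $\C$.
\end{lemma}

\begin{proof}
After a translation and a change of sign, assume that $\varphi>0$ on $[-t,t]$. For large $n$ write
\[
\varphi_n(s)=\varphi_n(0)\,e^{c_ns-d_ns^2/2}\prod_j(1-s/x_{j,n})e^{s/x_{j,n}},\qquad d_n\ge0,\quad|x_{j,n}|>t.
\]
The quantity $\log\frac{\varphi_n(0)^2}{\varphi_n(t)\varphi_n(-t)}$ is bounded, and it is at least $t^2(d_n+\sum_jx_{j,n}^{-2})$. The numbers $c_n=(\log\varphi_n)'(0)$ are bounded because $\log\varphi_n$ is concave and uniformly bounded on $[-t,t]$. Since $|(1-\zeta)e^\zeta|\le e^{|\zeta|^2/2}$, the $\varphi_n$ are locally bounded on $\C$. Vitali's theorem completes the proof.
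\end{proof}

\subsection{Proof of Theorem \ref{thm:bulk}}
The regular points form an open set, on which $\nu_E$ depends continuously on $E$. The mass of the largest atom of $\mu+\nu_E$ is therefore upper semicontinuous in $E$. So $\cR$ is open. Fix $E\in\cR$, and let $U$ and $c$ be as in \eqref{eq:regular}.

\emph{Step 1: a comparison of the two derivatives of the symbol.} Put
\[
H_n(z,w)=(1+w^2)\partial_w\Phi_n(z,w)-w=\int\frac{1+bw}{w-b}\,\dd\erd{K_n(z,\cdot)}(b).
\]
For $w\in\C_-$ and real $b$, the integrand has imaginary part $(1+b^2)|\Im w|/|b-w|^2$. It is holomorphic in $b\in\Cb_+$, so $\Im H_n>0$ on $\C_+\times\C_-$. We claim that for all $w\in\C_-$ and all $z\in\C_+$ in a fixed neighborhood of $E$,
\begin{equation}\label{eq:compare}
0\le-\Im\partial_z\Phi_n(z,w)\le c^{-1}\Im H_n(z,w)+C\Im z,
\end{equation}
with $C$ independent of $n$ and $w$.

Near all but finitely many $x\in U\cap\R$ we can factor $K_n(z,w)=k(z)\prod_j(b_j(z)-w)$, with $k\neq0$ and all $b_j$ holomorphic and real on $\R$. Condition (b) gives $b_j'(x)\ge0$. Applying \eqref{eq:regular} to the zeros $(x-\ii\eta,b_j(x-\ii\eta))$ and letting $\eta\downarrow0$ gives $cb_j'(x)\le1+b_j(x)^2$. Hence
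\[
-\Im\partial_z\Phi_n(x,w)=\frac1n\sum_j\frac{b_j'(x)|\Im w|}{|b_j(x)-w|^2}\le c^{-1}\Im H_n(x,w).
\]
By continuity this holds on all of $U\cap\R$.

The roots of $K_n(\cdot,w)$ lie in $\Cb_-$ and avoid $U\cap\R$. So $-\Im\partial_z\Phi_n(\cdot,w)$ is the Poisson integral of a positive measure of mass at most $\pi m_n/n$, whose density on $U\cap\R$ we have just bounded. The part of the Poisson integral over $U\cap\R$ is at most the positive harmonic function $c^{-1}\Im H_n(\cdot,w)$. The remaining part is $O(\Im z)$ near $E$. This proves \eqref{eq:compare}.

\emph{Step 2: the density.} Suppose first that $(\mu,\nu_E)$ has a saddle. Then $\kappa\ne1$ by Lemma \ref{lem:saddle}, so the construction \eqref{eq:Zn} applies at $z_0=E$. For $z\in\C_+$ near $E$, the limit of $(u_n(z),v_n(z))$ is $(u(z),v(z))$ by uniqueness. Thus $G$ continues analytically across $E$, and by \eqref{eq:Zn'},
\begin{equation}\label{eq:ZG}
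\frac1n\frac{Z_n'}{Z_n}\longrightarrow G\qquad\text{uniformly in a complex neighborhood of }E.
\end{equation}

Suppose next that $(\mu,\nu_E)$ has no saddle, and let $z_k\to E$ in $\C_+$. Choose a limit point $\nu_k$ of $\erd{K_n(z_k,\cdot)}$ for each $k$. Along a subsequence, $\nu_k\Rightarrow\nu$ and $(u(z_k),v(z_k))\to(u,v)$. Since $G_\nu=G_{\nu_E}$ on $\C_-$, the measure $\nu$ has the same atoms on $\Rh$ as $\nu_E$, and $(\mu,\nu)$ has no saddle. By Lemma \ref{lem:saddle}(1), $u$ and $v$ are distinct points of $\Rh$.

Letting $n\to\infty$ in \eqref{eq:compare} and using \eqref{eq:system}, we find
\[
0\le-\Im G(z_k)\le c^{-1}\Im\frac{1+u(z_k)v(z_k)}{v(z_k)-u(z_k)}+C\Im z_k\longrightarrow0 .
\]
Indeed, the quotient has a finite real limit, also when $u$ or $v$ is $\infty$.

So $\Im G$ extends continuously to $\cR$. By Stieltjes inversion, $\varrho=-\pi^{-1}\Im G$ is a continuous density of $\lambda\cT\mu$ there. We have also shown that a saddle exists whenever $\varrho(E)>0$.

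\emph{Step 3: the asymptotics.} Let $\varrho(E)>0$, and let $I$ be a small interval around $E$. For real $x$ near $I$, both $p_n$ and $K_n(x,\cdot)$ are real-rooted, and $\kappa_n(x)$ stays away from $1$. Theorem \ref{thm:Grace}(2) gives \eqref{eq:PR}.

Write $2Z_n(x)(1-\kappa_n(x))^{-1/2}=C_n(x)e^{-\ii\vartheta_n(x)}$ with $\vartheta_n$ continuous. The functions $\kappa_n$ are holomorphic and converge uniformly near $E$. Together with \eqref{eq:ZG}, this gives
\[
(\log C_n)'=n(\Re G+o(1)),\qquad\vartheta_n'=n(\pi\varrho+o(1)),\qquad\vartheta_n''=O(n).
\]
Formula \eqref{eq:PR} reads $T_np_n=C_n(\cos\vartheta_n+O(1/n))$. This proves \eqref{eq:cos} for real $s$.

For complex $s$, take any $x_n\in I$ and pass to a subsequence on which $x_n$ and $e^{\ii\vartheta_n(x_n)}$ converge. Lemma \ref{lem:normal} applies along this subsequence, and \eqref{eq:cos} follows. Hurwitz's theorem then gives the simplicity of the roots and the first formula in \eqref{eq:gaps}.

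At a root, $\cos\vartheta_n=O(1/n)$. So $\vartheta_n(x^\pm)-\vartheta_n(x)$ is within $O(1/n)$ of a multiple of $\pi$. By the first formula in \eqref{eq:gaps}, that multiple is $\pm\pi$. Taylor's formula gives $x^\pm-x=\pm\pi/\vartheta_n'(x)+O(n^{-2})$, which proves the second formula. \qed

\subsection{Proof of Theorem \ref{thm:edge}}
The map $(z,u)\mapsto(F-u,\partial_uF-1)$ vanishes at $(E,u_0)$, and its Jacobian there is $\partial_zF\,\partial_u^2F\ne0$. Hence for large $n$ there are real $(E_n,u_n)\to(E,u_0)$ with
\[
F_n(E_n,u_n)=u_n,\qquad\partial_uF_n(E_n,u_n)=1 .
\]
Let $v_n=\Theta_{\erd{p_n}}(u_n)$ and $D=u_n-v_n$. For $z$ near $E$ we apply \eqref{eq:sphere} to $p_n$ and $K_n(z,\cdot)$, keeping $(u,v)=(u_n,v_n)$ fixed. By (i), the numbers $\alpha_i$ and $\beta_j(z)$ are uniformly bounded. For real $z$ they are real, since $K_n(z,\cdot)$ is then real-rooted by Hurwitz's theorem.

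\emph{Step 1: the parameters.} Let $M_k=\frac1n\sum\alpha_i^k$ and $M_k^*=\frac1n\sum\beta_j(E_n)^k$. Then $M_1=M_1^*=0$ and $M_2M_2^*=1$. At $u_n$, differentiation gives
\[
\Theta_{\erd{p_n}}'=-M_2,\qquad\Theta_{\erd{p_n}}''=\frac2D(M_2-M_2^2-M_3).
\]
The same formulas hold for $K_n(E_n,\cdot)$ at $v_n$, with $M_k^*$ and $-D$ in place of $M_k$ and $D$. Choose $r=\pm M_2^{-1/2}$ in \eqref{eq:sphere}, and put
\[
\gamma_n=-(r^3M_3+r^{-3}M_3^*),\qquad L_n=\frac Dr\,\partial_z\partial_w\Phi_n(E_n,v_n).
\]
By the chain rule, at $(E_n,u_n)$ we have
\[
\partial_u^2F_n=\frac2D\Big(M_2^2M_3^*+\frac{M_3}{M_2}\Big)=-\frac{2\gamma_n}{Dr},\qquad\partial_zF_n=DrL_n.
\]
By (iii), we can fix the sign of $r$ so that $\gamma_n\to\gamma>0$ and $L_n\to L\ne0$. The constant in \eqref{eq:sigma} is $\sigma=\gamma^{1/3}/L$. From now on $z=E_n+\sigma sn^{-2/3}$, with $s$ in a bounded real interval.

\emph{Step 2: localization.} We claim that outside any fixed neighborhood of $x=0$ we have $|W|\le e^{-cn}$, for some $c>0$ and all large $n$.

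Otherwise there is a subsequence with points $x_n\to x\neq0$ on the sphere, and values of $s$, along which $\liminf n^{-1}\log|W(x_n)|\ge0$. We may assume that the empirical laws of $r\alpha_i$ and $r^{-1}\beta_j(z)$ converge to the laws of bounded real random variables $A$ and $B$. Both have mean $0$ and variance $1$, and $\E A^3+\E B^3=-\gamma$. By upper semicontinuity,
\[
0\le\E\log\frac{|1+Ax|^2}{1+|x|^2}+\E\log\frac{|1-Bx|^2}{1+|x|^2},
\]
where the quotients are read as $A^2$ and $B^2$ if $x=\infty$.

Each quotient has mean $1$. By Jensen's inequality both equal $1$ almost surely. Thus $A^2+2tA=1$ and $B^2-2tB=1$ with $t=\Re(1/x)$. Multiplying by $A$ and $B$ respectively and averaging gives $\E A^3=-2t=-\E B^3$. This contradicts $\gamma\ne0$.

\emph{Step 3: the local integral.} Write $x=\xi+\ii\eta$ and $W=e^{n\phi_n}$, where
\[
\phi_n=\frac1n\sum_i\log\big(1+r\alpha_i(\xi+\ii\eta)\big)+\frac1n\sum_j\log\big(1-r^{-1}\beta_j(z)(\xi-\ii\eta)\big)-\log(1+\xi^2+\eta^2).
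\]
These functions of $(z,\xi,\eta)$ are holomorphic and uniformly bounded in a fixed neighborhood of $(E,0,0)$ in $\C^3$. Note that $\frac1n\sum_j\beta_j(z)=1+D\,\partial_w\Phi_n(z,v_n)$. With $R=|\xi|+|\eta|$, Taylor expansion gives
\begin{equation}\label{eq:taylor}
\phi_n=-2\xi^2+\frac{\ii\gamma_n}3\eta^3-L_n(z-E_n)(\xi-\ii\eta)+O\big(|\xi|R^2+R^4+n^{-2/3}R^2+n^{-4/3}R\big).
\end{equation}

Fix a small $\eta_0>0$. By Step 2 we may restrict the integral to $|\xi|\le\eta_0^2$ and $|\eta|\le\eta_0$, at an exponentially small cost. For fixed $\xi$, deform the segment $[-\eta_0,\eta_0]$ upward. The new path consists of the parts of the rays $\arg\eta=5\pi/6$ and $\arg\eta=\pi/6$ with $|\Re\eta|\le\eta_0$, joined to $\mp\eta_0$ by vertical segments.

On the vertical segments, $\Re\eta^2\ge\frac23\eta_0^2$ and $\partial_\eta\phi_n=\ii\gamma\eta^2+O(\eta_0^3)+o(1)$. So $\Re\phi_n$ decreases upward along them. By Step 2, their contribution is exponentially small.

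On the rays $\ii\eta^3=-|\eta|^3$. For small $\eta_0$, \eqref{eq:taylor} therefore gives
\[
n\Re\phi_n\le-n\xi^2-\tfrac16n\gamma|\eta|^3+Cn^{1/3}R.
\]
Substitute $\xi=n^{-1/2}t_1$ and $\eta=(n\gamma)^{-1/3}t_2$. Then $n\phi_n\to-2t_1^2+\ii t_2^3/3+\ii st_2$, and the last bound justifies dominated convergence. The integral over $t_1$ is $\sqrt{\pi/2}$, and the integral over $t_2$ is $2\pi\Ai(s)$. Hence
\[
T_np_n(z)=\frac{p_n(u_n)K_n(z,v_n)}{D^n}\,\sqrt{2\pi}\,\gamma^{-1/3}n^{1/6}\big(\Ai(s)+o(1)\big).
\]
Finally, $K_n(z,v_n)=K_n(E_n,v_n)\exp(n^{1/3}g_n\sigma s+O(n^{-1/3}))$ with the real number $g_n=\partial_z\Phi_n(E_n,v_n)$. This proves the theorem for real $s$, and Lemma \ref{lem:normal} extends it to $\C$. \qed

\subsection{Proof of Theorem \ref{thm:entire}}
Let $p$ be a real-rooted polynomial, let $x\in\R$, and let $u\in\C_+$ satisfy $(u-x)p'(u)/p(u)=k$. Regard $p$ as an element of $\cP_n$ for large $n$, and take $q(w)=(x-w)^{n-k}$. Then
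\[
\{p,q\}=\frac{(n-k)!}{n!}\,p^{(k)}(x).
\]
The pair $(u,v)$ with $v=u-\frac nk(u-x)$ is a saddle, and
\[
h=\frac k{n-k},\qquad|\alpha_i|\le1+\frac{n|u-x|}{k\Im u},\qquad Z=\frac{k^k(n-k)^{n-k}}{n^n}\,\frac{p(u)}{(u-x)^k}.
\]
Exactly $k$ of the $\beta_j$ equal $1$, and the others equal $-h$. As $n\to\infty$, therefore,
\[
\kappa\to\kappa_\infty=-\frac{(u-x)^2}k\Big(\frac{p'}p\Big)'(u),\qquad\limsup\delta^2\le\frac{|u-x|^2}{k(\Im u)^2}.
\]
If $|1-\kappa_\infty|>\eps$, Theorem \ref{thm:Grace}(2) gives in the limit
\begin{equation}\label{eq:derivative}
p^{(k)}(x)=2\Big(\frac ke\Big)^k\Re\left[\frac{p(u)}{(u-x)^k}\left(\frac1{\sqrt{1-\kappa_\infty}}+O\Big(\frac{|u-x|^2}{k(\Im u)^2}\Big)\right)\right],
\end{equation}
with a constant depending only on $\eps$. The condition $\kappa_\infty\ne1$ says that $u$ is a simple solution of its equation. So \eqref{eq:derivative} extends to all $p\in\LP$, by approximation and Hurwitz's theorem.

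Now $\Im g\le0$ and $\Im g(u_0)<0$, so $1/g$ is a self-map of $\C_+$. It fixes $u_0$ and is not the identity. By Schwarz's lemma, $-u_0^2g'(u_0)\ne1$. Thus for large $k$ and $z$ near $0$, the equation $(u-z)f_k'(u)/f_k(u)=k$ has holomorphic solutions $u_k(z)$ that converge uniformly, with $u_k(0)\to u_0$.

The logarithmic derivative of $f_k(u_k(z))/(u_k(z)-z)^k$ is $k/(u_k(z)-z)$. Between $z=0$ and $z=s/k$, this function therefore changes by the factor $\exp(sg(u_0)+o(1))$. Formula \eqref{eq:derivative} at $x=s/k$ proves the theorem for real $s$. Lemma \ref{lem:normal}, applied along subsequences on which the phase converges, proves it for complex $s$. \qed

\section{Proofs of the corollaries}\label{sec:cors}

\subsection{Proof of Corollary \ref{cor:necessary}}
For a non-split limit, Lemma \ref{lem:symbol} gives $\chi<1$, so all non-atomic measures are admissible. One implication is therefore Theorem \ref{thm:global}.

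For the converse, let $\Phi$ and $\tilde\Phi$ be two limit points of $(\Phi_n)$. They induce the same map $\cT$ on non-atomic measures. If $\Theta:\C_+\to\C_-$ is holomorphic with relatively compact image, then $1/(u-\Theta(u))$ is the Cauchy transform of a probability measure $\mu$ on $\R$ with bounded density. For this measure $\Theta_\mu=\Theta$.

The constant function $\Theta\equiv w$ forces $v=w$. So \eqref{eq:G} gives $\partial_z\Phi=\partial_z\tilde\Phi$ everywhere.

Next fix $(z,w)$ with $\partial_z\partial_w\Phi(z,w)\ne0$, and take $\Theta(u)=w+\eps\frac{u-\ii}{u+\ii}$. Let $(u,v)$ and $(\tilde u,\tilde v)$ be the solutions of \eqref{eq:system} for $\Phi$ and $\tilde\Phi$. For small $\eps$, the function $\partial_z\Phi(z,\cdot)$ is injective on the image of $\Theta$. Hence \eqref{eq:G} gives $v=\tilde v$. Since $\Theta$ is injective, also $u=\tilde u$. By \eqref{eq:system}, $\partial_w\Phi(z,v)=\partial_w\tilde\Phi(z,v)$.

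Letting $\eps\to0$ shows that $\partial_w\Phi=\partial_w\tilde\Phi$ on a dense set. Both functions vanish at $(\ii,-\ii)$, so $\Phi=\tilde\Phi$. The normal family $(\Phi_n)$ thus has a single limit point. \qed

\subsection{Proof of Corollary \ref{cor:affine}}
We use the Helton--Vinnikov theorem \cite{HV} in the form given in \cite[Corollary 6.7]{BB10}. It says that a real polynomial of total degree $d$ with no zeros in $\C_+\times\C_+$ equals $\pm\det(zA+wB+C)$, for real symmetric $d\times d$ matrices with $A,B\ge0$. Borcea and Br\"and\'en already applied it to preservers in \cite{BBmaj}.

The symbol $K_n$ is monic of degree $n$ in $z$. A branch of its zero set with $z\sim cw^\theta$ as $w\to\infty$, where $c\neq0$ and $\theta>1$, would meet $\C_+\times\C_-$. So all branches are $O(|w|)$, and $K_n$ has total degree $n$. In the representation of $K_n(z,-w)$ the matrix $A$ is therefore positive definite. After a congruence,
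\[
K_n(z,w)=\det(z-C_n-wB_n),\qquad B_n\ge0.
\]
By hypothesis, $C_n$ and $C_n+B_n$ have bounded norms. Along a subsequence, the joint moments of $(B_n,C_n)$ converge to those of a pair $(\ob,\oc)$ in a $W^*$-probability space with trace $\tau$. Expanding for large $z$ and continuing analytically, we get
\[
\partial_z\Phi=\tau(R),\qquad\partial_w\Phi=-\tau(\ob R),\qquad R=(z-\oc-w\ob)^{-1},\quad\|R\|\le1/\Im z.
\]
In particular $\chi=0$ on $\R$. Also $\chi(\infty)<1$ by Lemma \ref{lem:symbol}. So every measure on $\R$ is admissible. By continuity we may assume that $\mu$ is not a point mass.

Let $\Im z$ be large. We have $\Theta_\mu(u)\to\tau(\ox)$ as $u\to\infty$, and $|\partial_w\Phi|\le\|\ob\|/\Im z$. So the self-map $v\mapsto\Theta_\mu(v-1/\partial_w\Phi(z,v))$ of $\C_-$ preserves the set $|v|\le\|\ox\|+1$. Its iterates converge to its fixed point $v(z)$, because $|\kappa|<1$. Hence $|v(z)|\le\|\ox\|+1$.

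Take $w=v=v(z)$ in $R$, and set
\[
\oy=\ob^{1/2}R\ob^{1/2},\qquad g=\tau(\oy)=\frac1{u-v},\qquad\ox_1=\ox-v,\qquad\ox_2=\ox_1(1-g\ox_1)^{-1}.
\]
Then $\ox_2=-(u-v)\alpha(\ox)$, so $\tau(\ox_2)=0$. Since $1-\oy\ox_1=(1-(\oy-g)\ox_2)(1-g\ox_1)$, we obtain
\begin{align*}
(z-\oc-\ob^{1/2}\ox\ob^{1/2})^{-1}&=R+R\ob^{1/2}\ox_1(1-\oy\ox_1)^{-1}\ob^{1/2}R\\
&=R+\sum_{k\ge0}R\ob^{1/2}\ox_2\big((\oy-g)\ox_2\big)^k\ob^{1/2}R.
\end{align*}
The series converges in norm for large $\Im z$.

The trace of its $k$-th term is $\tau\big(\ob^{1/2}R^2\ob^{1/2}\,\ox_2((\oy-g)\ox_2)^k\big)$. Split $\ob^{1/2}R^2\ob^{1/2}$ into a scalar and a centered part. Both resulting words are alternating products of centered elements, so their traces vanish by freeness. The Cauchy transform of $\oc+\ob^{1/2}\ox\ob^{1/2}$ is therefore $\tau(R)=\partial_z\Phi(z,v(z))=G(z)$. \qed

\subsection{Proof of Corollary \ref{cor:conv}}
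(1) For $K_n(z,w)=q_n(z-w)$, Assumption \ref{ass} holds with $\lambda=1$ and $\partial_z\Phi=-\partial_w\Phi=G_\nu(z-w)$. This $\Phi$ is not split, and $\chi=0$. Zeros of $K_n$ satisfy $\Im z=\Im w$, so every $E$ is regular. The measure $\nu_E$ is the image of $\nu$ under $b\mapsto E-b$.

Thus $\R\setminus\cR$ is the stated set. It is finite, because every atom $a$ that occurs has $\mu(\{a\})\ge1-\max_b\nu(\{b\})>0$, and likewise for $b$. Now Theorem \ref{thm:bulk} applies. If $\mu\boxplus\nu$ has no atoms, the open set $\{E\in\cR:\varrho(E)>0\}$ has full measure. Exhausting it by compact sets gives the last assertion.

(2) For $K_n(z,w)=\prod_j(z-y_jw)$, Assumption \ref{ass} holds with
\[
\partial_z\Phi=\int\frac{\dd\nu(y)}{z-yw},\qquad\partial_w\Phi=-\int\frac{y\,\dd\nu(y)}{z-yw}.
\]
This $\Phi$ is not split. We have $\chi=0$ on $\R$ and $\chi(\infty)=\nu(\{0\})<1$. Zeros of $K_n$ with $w\in\C_-$ satisfy
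\[
-\Im z=\frac{|z|\,|\Im w|}{|w|}\ge\frac{2|z|\,|\Im w|}{1+|w|^2}.
\]
So every $E\ne0$ is regular, and $\nu_E$ is the image of $\nu$ under $b\mapsto E/b$. The rest is as in (1).

(3) For the additive convolution, $F(z,u)=z-\Theta_\nu(z-\Theta_\mu(u))$. The Nevanlinna representation gives $-\Theta_\mu'(u)=\int(u-t)^{-2}\dd\varpi(t)$ for a nonzero positive measure $\varpi$ on $(-\infty,a_+]$. Hence $\Theta_\mu'<0<\Theta_\mu''$ on $(a_+,\infty)$, and $\Theta_\mu'(u)\to0$ as $u\to\infty$.

For $\eta>0$, the Cauchy--Schwarz inequality gives
\[
G_\mu(u)\le\eta^{-1}+\mu([a_+-\eta,a_+])^{1/2}\,|G_\mu'(u)|^{1/2}.
\]
By hypothesis, $|G_\mu'(u)|\to\infty$ as $u\downarrow a_+$, and $a_+$ is not an atom. So $1-\Theta_\mu'=|G_\mu'|/G_\mu^2\to\infty$ as $u\downarrow a_+$. The same statements hold for $\nu$.

Define $u>a_+$ and $\tilde u>b_+$ by $G_\mu(u)=G_\nu(\tilde u)=g$. As $g$ increases over its range, the product $\Theta_\mu'(u)\Theta_\nu'(\tilde u)$ increases from $0$ to $\infty$. Where it equals $1$, put $u_0=u$, $v_0=u-1/g$ and $E=u+\tilde u-1/g$. Conditions (i) and (ii) of Definition \ref{def:edge} hold, and
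\[
\partial_uF=1,\qquad\partial_u^2F=\Theta_\nu'\Theta_\mu''-\Theta_\nu''(\Theta_\mu')^2<0,\qquad\partial_zF=1-\Theta_\nu'>0.
\]
So $E$ is a soft edge with $\sigma>0$.

It remains to exclude roots to the right of $E_n$. The $R$-transform inequality of Marcus, Spielman and Srivastava \cite{MSS} implies the following. If $u$ and $\tilde u$ lie to the right of the roots of $p$ and $q$ respectively, and $G_{\erd p}(u)=G_{\erd q}(\tilde u)=g$, then every root of $p\boxplus_nq$ is at most $u+\tilde u-1/g$. The point $E_n$ in the proof of Theorem \ref{thm:edge} has this form, with $u=u_n$ and $\tilde u=E_n-v_n$. Theorem \ref{thm:edge} and Hurwitz's theorem now give the claim. \qed

\subsection{Proof of Corollary \ref{cor:FR}}
Condition \eqref{eq:balance} excludes a Gaussian factor in $f$. Choose $r_k\to\infty$ with $N(r_k)\sim k$. Put $f_k(z)=f(r_kz)$ and $g_k=f_k'/(kf_k)$.

The zero counting measures of $f_k$, divided by $k$, converge vaguely to $\frac\rho2|a|^{\rho-1}\dd a$. By Karamata's theorem \cite{BGT}, they converge weakly after multiplication by $(1+a^2)^{-1}$. Hence $\Im g_k\to\Im g_*$ on $\C_+$, where
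\[
g_*(u)=\frac{\pi\rho}{2\sin(\pi\rho/2)}\,\frac{(-\ii u)^\rho}u.
\]
By \eqref{eq:balance}, $g_k(\ii)$ is bounded. So every subsequence of $g_k$ has a further subsequence converging to $g=g_*+c$ for some $c\in\R$. Moreover, \eqref{eq:balance} gives $|g(\ii y)|\le Cy^{\rho-1}$ for all $y>0$.

If $\rho\ne1$, this bound forces $c=0$. Then $ug(u)=1$ has a solution $u_0$ on the positive imaginary axis. If $\rho=1$, then $g$ is the constant $c-\ii\pi/2$, and we take $u_0=1/g$. In both cases Theorem \ref{thm:entire} applies, and $\Im g(u_0)$ does not depend on the subsequence. Put
\[
\ell_k=\frac{\pi r_k}{k\,|\Im g(u_0)|}.
\]
The phase of the cosine can be removed by a shift with $|D_k|\le\ell_k$.

Fix a metric for locally uniform convergence. Let $d_k$ be the distance from $\cos\pi z$ to the set of functions $Ae^{Bz}f^{(k)}(\ell_kz+D)$ with $A,B\in\R$ and $|D|\le\ell_k$. We have shown that every subsequence of $d_k$ has a further subsequence tending to $0$. Hence $d_k\to0$. If $N_\pm(r)\sim r/\ell$, then $\ell_k=2r_k/k\to\ell$.

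Finally we verify \eqref{eq:balance} in the three stated cases. Let $a_j$ be the nonzero zeros of $f$. Karamata's theorem bounds each of the following sums by $O(N(r)/r)$:
\[
\sum_j\frac1{|\ii r-a_j|}\quad(\rho<1),\qquad
\sum_j\Big|\frac1{\ii r-a_j}+\frac1{a_j}\Big|\quad(1<\rho<2),\qquad
\sum_j\frac r{r^2+a_j^2}\quad(0<\rho<2).
\]
By Hadamard's factorization, the first two bounds settle the case of order $\rho\ne1$. The third settles the even case, in which $f'(\ii r)/f(\ii r)$ is purely imaginary.

If $f$ has exponential type and $N_\pm(r)\sim r/\ell$, then
\[
\frac{f'(\ii r)}{f(\ii r)}=\sum_{|a_j|\le r}\frac1{a_j}+O(1).
\]
These partial sums are bounded for every function of exponential type, by Lindel\"of's theorem \cite[Theorem 2.10.1]{Boas}. \qed

\end{document}
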